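\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,dsfont,esint,enumerate}
\usepackage[T1]{fontenc}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{theor}{Theorem}
\newtheorem{prop}[theor]{Proposition}
\newtheorem{lem}{Lemma}[section]
\newtheorem*{condP}{Condition (Poly$_\eta$)}
\newtheorem*{condF}{Condition (Fill)}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Md}{\mathbb M}
\newcommand{\Pc}{\mathcal P}
\newcommand{\Ic}{\mathcal I}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Fc}{\mathcal F}
\newcommand{\Cc}{\mathcal C}
\newcommand{\Bb}{\bar{\boldsymbol B}}
\newcommand{\Aa}{\boldsymbol a}
\newcommand{\D}{\operatorname{D}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\Sym}{{\operatorname{sym}}}
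\newcommand{\one}{\mathds 1}
\newcommand{\expec}[1]{\mathbb E\big[#1\big]}
\newcommand{\pr}[1]{\mathbb P\big[#1\big]}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[The Brinkman--Roscoe law for dense suspensions]{Multiscale percolation and the Brinkman--Roscoe law for dense suspensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the effective viscosity of a broadly polydisperse random suspension at arbitrary volume fraction. Rigid particles are drawn from a Poisson process, and they are either allowed to merge or thinned to a hardcore packing. If each octave of sizes carries a volume fraction at most $\eta\ll1$, we prove that the effective viscosity equals $(1-\phi)^{-\alpha+O(\eta^c)}$. Here $\phi$ is the total volume fraction and $\alpha$ is the Einstein coefficient of the particle shape, which is $\frac52$ for spheres in 3D. This is the law proposed by Brinkman and Roscoe in 1952. No separation of scales is assumed. The estimate is uniform in the number of octaves, so that $\phi$ may be arbitrarily close to~$1$ and the viscosity arbitrarily large. The proof combines a multiscale percolation argument with a construction of velocity and stress fields from large scales to small ones. The same method justifies the differential scheme for elastic solids with rigid inclusions, and Archie's law for porous conductors.
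\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}
On large scales, a Stokes fluid carrying small rigid particles behaves like a homogeneous fluid with a larger viscosity $\Bb$. The basic question of suspension rheology is how $\Bb$ depends on the volume fraction $\phi$ of the particles. The \emph{existence} of $\Bb$ is well understood. It was proved for uniformly separated particles in~\cite{DG-ARMA}, under moment conditions on the gaps in~\cite{D22}, and, by Duerinckx and Gloria~\cite{DG}, under moment conditions on clusters of close particles. The work~\cite{DG} allows for contacts and is our starting point. Rigorous formulas for the \emph{value} of $\Bb$ in random suspensions concern the dilute regime. They are Einstein's formula $\Bb=(1+\frac52\phi)\Id+o(\phi)$ for spheres in 3D and its higher-order corrections, see~\cite{GVH,GV,DG-Einstein} and references therein.

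Away from the dilute regime, applications rely on the formula
\begin{equation}\label{eq:BR}
\Bb\,=\,(1-\phi)^{-5/2}\Id
\end{equation}
of Brinkman~\cite{Brinkman} and Roscoe~\cite{Roscoe}, and on variants such as the Krieger--Dougherty law~\cite{KD}. It is derived by adding the particles in infinitesimal batches and pretending that each batch sees the previous mixture as a homogeneous fluid, to which Einstein's formula applies. This is Bruggeman's differential scheme~\cite{Bruggeman}. It is not exact for identical spheres, and Roscoe proposed~\eqref{eq:BR} for spheres of very diverse sizes. Schemes of this type are known to be realized by iterated homogenization, where the ratios of consecutive sizes are sent to infinity before the number of batches~\cite{Milton,Norris,Avellaneda}. To our knowledge, \eqref{eq:BR} has not been established for a random suspension with a continuous distribution of sizes.

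We prove~\eqref{eq:BR} for Poisson suspensions and for associated hardcore packings, in any dimension and for any convex shape. The only smallness assumption is that no single octave of sizes carries much volume. The argument has two parts.
\begin{enumerate}[$\bullet$]
\item The probabilistic part deals with contacts. Small particles can bridge the gap between large ones and force them to move together, so that the flow on one scale depends on all smaller scales. We organize the particles into a hierarchy of cells, in which small clusters are promoted to larger scales. The hierarchy is built from small scales to large ones, but it retains enough independence to be read in the opposite direction, cf.~Section~\ref{sec:perco}.
\smallskip
\item The analytical part constructs a test velocity and a test stress, starting from the largest particles. Each level of sizes multiplies their energies by the factor that Einstein's formula predicts. To keep errors from piling up, we propagate a second quantity, which shows that almost all of the energy is located where the field is nearly constant on the scale of the next particles. This gives matching upper and lower bounds, cf.~Theorem~\ref{th:main}. We never homogenize the small scales, whose contrast is infinite.
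\end{enumerate}

Several ingredients have a history. Comparison with compactly supported single-particle fields is how Einstein's formula is proved in~\cite{DG-Einstein}, and divergence-free truncation around clusters is the key tool of~\cite{DG}. The absence of percolation in sparse multiscale Boolean models is due to Menshikov, Popov, and Vachkovskaia~\cite{MPV} and to Gou\'er\'e~\cite{Gouere}, and promoting clusters to the next scale is a standard device of multiscale analysis. Homogenization with many scales and bounded ratios was studied in~\cite{BAO} for periodic potentials, and scale-by-scale arguments give sharp asymptotics for diffusions in critically correlated drifts~\cite{CMOW,ABK}. These last works involve no rigidity constraint.

\section{Main results}
\subsection{Polydisperse suspensions}
Fix $d\ge2$ and an open convex set $K$ with $0\in K\subset B$, where $B$ is the unit ball. Let $\nu$ be a nonzero finite measure on $[1,\infty)$, with total mass~$\Lambda$. Let $\Pc$ be a Poisson process of triples $(x,r,O)\in\R^d\times[1,\infty)\times SO(d)$ with intensity
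\[
\frac{dx\,\nu(dr)\,dO}{r^d|K|},
\]
where $dO$ is the Haar probability measure. We identify a triple with the \emph{particle} $I=x+rOK$, of center $x$ and size $r$. Thus $\nu(dr)$ is the volume of the particles of size in $dr$ per unit volume of space, counted with overlaps.

\begin{condP}[Broad size distribution]
For all $r\ge1$ we have $\nu([r,2r))\le\eta$.
\end{condP}

This puts no restriction on $\Lambda$. A typical example is the self-similar law $\nu(dr)=\eta\frac{dr}r$ on $[1,R]$, for which $\Lambda=\eta\log R$.

Let $\Ic^+$ be the union of all particles. Let $\Pc^-$ be the family of those particles whose closure does not meet the boundary of any other particle of larger or equal size, and let $\Ic^-$ be their union. We allow any solid phase between these two sets.

\begin{condF}[Admissible solid phases]
The open set $\Ic$ is a measurable translation-covariant function of $\Pc$, and $\Ic^-\subset\Ic\subset\Ic^+$.
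\end{condF}

We write $\phi:=\pr{0\in\Ic}$ for the volume fraction. Here are three examples.
\begin{enumerate}[(a)]
\item \emph{Boolean model:} $\Ic=\Ic^+$. Overlapping particles form rigid aggregates, and $\phi=1-e^{-\Lambda}$.
\item \emph{Random sequential packing:} In each component of $\Ic^+$, inspect the particles by decreasing size, breaking ties lexicographically, and keep a particle if it is disjoint from those already kept. (Components are bounded by Proposition~\ref{prop:clust} below.) This gives disjoint particles with arbitrarily small gaps. A discarded particle of $\Pc^-$ meets a kept particle without meeting its boundary, hence is contained in it. So (Fill) holds.
\item \emph{A simpler hardcore model:} $\Ic=\Ic^-$. Two particles of $\Pc^-$ are disjoint or nested, so the maximal ones form a packing.
\end{enumerate}
These suspensions do not percolate, however large $\phi$ is. We recover this fact, which goes back to~\cite{MPV,Gouere}, in the following form.

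\begin{prop}[Clusters]\label{prop:clust}
There is $\eta_0=\eta_0(d,K)>0$ such that, under {\rm(Poly$_\eta$)} with $\eta\le\eta_0$, there is $\rho>0$ for which
\[
\pr{\text{a component of $\Ic^++\rho B$ of diameter $>R$ meets $B_R$}}\,\to\,0\qquad\text{as $R\uparrow\infty$}.
\]If $\nu$ has compact support, the convergence is faster than any power of $R$.
\end{prop}

\subsection{Effective viscosity}
As in~\cite{DG}, the effective viscosity is defined for trace-free symmetric matrices $E\in\Md_0^\Sym$ by
\begin{multline}\label{eq:cell}
E:\Bb E\,:=\,\inf\Big\{\expec{|\!\D(\psi)+E|^2}~:~\nabla\psi\text{ stationary and square-integrable},\\
\expec{\nabla\psi}=0,~\Div(\psi)=0,~(\D(\psi)+E)|_{\Ic}=0\Big\}.
\end{multline}
By~\cite[Theorem~3]{DG}, if $\Ic$ is stationary and ergodic, and if for some $\rho>0$ the component of $\Ic+\rho B$ closest to the origin has a diameter with high enough moments, then the Stokes flow with rigid particles $\varepsilon\Ic$ in a bounded Lipschitz domain converges almost surely, weakly in~$H^1$, to the Stokes flow with viscosity $\Bb$. Proposition~\ref{prop:clust} provides these moments when $\nu$ has compact support, since the distance from the origin to $\Ic^-$ then has exponential tails.

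The response of a single particle is the symmetric map $P$ on $\Md_0^\Sym$ given by
\begin{equation}\label{eq:P}
E:PE\,:=\,\min\Big\{\int_{\R^d}|\!\D(\psi)|^2~:~\nabla\psi\in L^2(\R^d),~\Div(\psi)=0,~\D(\psi)|_K=-E\Big\}.
\end{equation}
The \emph{Einstein coefficient}, or intrinsic viscosity, is
\[
\alpha\,:=\,\frac{\tr P}{|K|\dim\Md_0^\Sym}\,\ge\,1.
\]
For $K=B$ we have $\alpha=\frac{d+2}2$, see e.g.~\cite{DG-Einstein}.

\begin{theor}[Brinkman--Roscoe law]\label{th:main}
There are $\eta_0,c,C>0$, depending only on $d$ and $K$, such that the following holds. Under {\rm(Poly$_\eta$)} with $\eta\le\eta_0$ and {\rm(Fill)}, we have
\begin{equation}\label{eq:main}
(1-\phi)^{-\alpha+C\eta^c}\Id~\le~\Bb~\le~(1-\phi)^{-\alpha-C\eta^c}\Id,
\end{equation}
and
\begin{equation}\label{eq:phi}
(1-C\eta^c)\Lambda~\le~\log\tfrac1{1-\phi}~\le~\Lambda.
\end{equation}
\end{theor}

For identical particles we can take $\eta=\Lambda$, and~\eqref{eq:main} is Einstein's formula. At fixed $\Lambda$, it shows that~\eqref{eq:BR} becomes exact as the size distribution broadens, whatever its profile. At fixed $\eta$, it shows that the viscosity blows up like a power of $1-\phi$ as $\phi\uparrow1$, and it identifies the exponent up to $O(\eta^c)$. Note also that $\Bb$ is finite under the sole moment condition $\Lambda<\infty$. This condition is necessary for the Boolean model to contain any fluid.

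Some smallness of $\eta$ is needed, since the Boolean model with identical particles percolates for large $\Lambda$. The theorem thus says nothing about the jamming of monodisperse suspensions. The exponent $c$ given by the proof is small, whereas we expect $c=1$. For unbounded sizes, the theorem concerns the quantity~\eqref{eq:cell}, and we do not prove convergence of boundary value problems.

\subsection{Elasticity and conduction}
The method also applies when the differential scheme is a nonlinear system, and when the particles are voids. Take $K=B$ for simplicity.

First let $d=3$. An isotropic stiffness tensor $\Aa$ with bulk and shear moduli $\kappa,G>0$ acts by $E:\Aa E=\kappa(\tr E)^2+2G|E^\circ|^2$, where $E^\circ$ is the trace-free part of $E$. Given such a tensor $\Aa_0$, define the effective stiffness $\bar\Aa$ on symmetric matrices as in~\eqref{eq:cell}, with the energy density $(\D(\psi)+E):\Aa_0(\D(\psi)+E)$ and without the constraint $\Div(\psi)=0$. The differential scheme~\cite{McLaughlin,Norris} is the solution $\Aa(s)$ of
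\begin{equation}\label{eq:ODE}
\kappa'=\kappa+\tfrac43G,\qquad G'=\frac{5G(3\kappa+4G)}{6(\kappa+2G)},\qquad\Aa(0)=\Aa_0.
\end{equation}
Next, for $d\ge2$, define the effective conductivity of the pore space by
\[
\xi\cdot\bar A\xi\,:=\,\inf\big\{\expec{\one_{\R^d\setminus\Ic}\,|\nabla u+\xi|^2}~:~\nabla u\text{ stationary, square-integrable, and centered}\big\}.
\]

\begin{theor}[Differential scheme and Archie's law]\label{th:other}
Let $K=B$, and assume {\rm(Fill)} and {\rm(Poly$_\eta$)} with $\eta\le\eta_0$.
\begin{enumerate}[(i)]
\item \emph{Rigid inclusions in an elastic solid:} For $d=3$ and $s:=\log\frac1{1-\phi}$,
\[
(1-\phi)^{C\eta^c}\Aa(s)~\le~\bar\Aa~\le~(1-\phi)^{-C\eta^c}\Aa(s).
\]
\item \emph{Insulating grains:}
\[
(1-\phi)^{\frac d{d-1}+C\eta^c}\Id~\le~\bar A~\le~(1-\phi)^{\frac d{d-1}-C\eta^c}\Id.
\]
\end{enumerate}
The constants $\eta_0,c,C>0$ depend only on $d$ and, in~(i), on the initial ratio $\kappa/G$.
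\end{theor}

Item~(ii) is Archie's power law~\cite{Archie} relating conductivity to porosity, with the exponent $\frac32$ that Sen, Scala, and Cohen~\cite{SSC} predicted for spherical grains in 3D.

\subsection*{Notation}
\begin{enumerate}[$\bullet$]
\item $\D(v)$ is the symmetrized gradient, $B_r(x)$ is a ball, and $B_r:=B_r(0)$. For a ball or a cube $Q$, we write $\theta Q$ for its concentric dilate. The expectation of a stationary field is taken at the origin.
\item $C$ denotes constants that depend only on $d$ and $K$, and $\lesssim$ stands for $\le C\times$.
\item We set $M:=\lfloor\eta^{-1/C_*}\rfloor$, where $C_*=C_*(d)$ is chosen last, and we take $\eta_0$ so small that $M$ is large. The symbol $M^C$ denotes a power of $M$ with an exponent depending only on~$d$, and not on $C_*$. Finitely many such powers occur, and $C_*$ is chosen such that $\eta M^C\le\frac1M$ for all of them.
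\item We use the scales
\[
L:=M^{2d+2},\qquad r_k:=L^k,\qquad t_k:=Mr_k.
\]
A particle has \emph{level} $k\ge1$ if $r_{k-1}\le r<r_k$. We set $\nu_k:=\nu([r_{k-1},r_k))$, so that $\nu_k\le\eta M$ and $\sum_k\nu_k=\Lambda$.
\end{enumerate}

\section{Multiscale percolation}\label{sec:perco}
\subsection{A hierarchy of blocks}
The \emph{blocks} of level $k\ge1$ are the cubes of a grid of side $t_{k+1}$. The grids are nested, so each block has a parent, and each block of level $k\ge2$ has $L^d$ children. We choose the grids at random, independently of $\Pc$: the first is shifted uniformly, and each subsequent one is uniform among the $L^d$ possibilities. All constructions below are then stationary.

The \emph{own particles} of a block of level $k$ are the particles of level $k$ centered in it. Its \emph{content} is the family of all particles of level $\le k$ centered in it. We define the state of a block by induction on its level. The \emph{objects} of a block are its own particles and its bad children. The block is
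\begin{enumerate}[---]
\item \emph{vacant} if it has no object, and \emph{occupied} otherwise;
\item \emph{simple} if it has exactly one object and no child other than this object is occupied;
\item \emph{bad} if it is occupied and not simple.
\end{enumerate}
A block is \emph{active} if it is simple and its parent is vacant.

Let $p_k$ and $q_k$ be the probabilities that a given block of level $k$ is occupied and bad, respectively, with $p_0=q_0=0$. Let $\Fc_k$ be the $\sigma$-algebra generated by the grids, the particles of level $>k$, the states of the blocks of level $>k$, and the set of bad blocks of level $k$. The active blocks of level $>k$ and their objects are $\Fc_k$-measurable.

\begin{lem}\label{lem:blocks}$ $
\begin{enumerate}[(i)]
\item We have $\sup_kp_k\le\eta M^C$, $\sum_kp_k\le M^C\Lambda$, and $\sum_kq_k\le\eta M^C\Lambda$. If $\nu$ has compact support, then $p_k$ decays faster than any exponential in $k$.
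\item Let $Q$ be a block of level $k$. On the event that its parent is vacant, the conditional law of the content of $Q$ given $\Fc_k$ is its original law conditioned on $Q$ not being bad.
\end{enumerate}
\end{lem}

\begin{proof}
The mean number $\lambda_k$ of own particles satisfies $\lambda_k\le M^C\nu_k$. Set $\bar\lambda:=\sup_k\lambda_k\le\eta M^C$. A bad block has an object and, in addition, another own particle or another occupied child. The children and the own particles are independent, hence
\begin{equation}\label{eq:pq}
p_k\le\lambda_k+L^dq_{k-1},\qquad q_k\le(\lambda_k+L^dq_{k-1})(\lambda_k+L^dp_{k-1}).
\end{equation}
Since $6L^{2d}\bar\lambda\le1$, induction gives $p_k\le2\bar\lambda$ and $q_k\le L^{-d}\bar\lambda$. Therefore $q_k\le3L^d\bar\lambda(\lambda_k+L^dq_{k-1})$. Summing over $k$ and absorbing the last term gives $\sum_kq_k\le6L^d\bar\lambda\sum_k\lambda_k$, and the bound on $\sum_kp_k$ follows from~\eqref{eq:pq}. If $\lambda_k=0$ for large $k$, then $q_k\le L^{2d}p_{k-1}q_{k-1}$ and $p_k\le L^dq_{k-1}$ for such $k$. As $p_k\to0$, this completes the proof of~(i).

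For~(ii), fix the grids. The parent is vacant if and only if $Q$ is not bad, the other children are not bad, and the parent has no own particle. The last two conditions do not involve the content of $Q$. On this event, the variables generating $\Fc_k$ do not involve it either, because a block influences the states of its higher ancestors only through the state of its parent. The claim follows since the content of $Q$ is independent of the other particles.
\end{proof}

\subsection{Cells}
Suppose that the object of an active block $Q$ of level $k$ is a particle. We call this particle \emph{central} if its center is at distance $\ge Mt_k$ from $\partial Q$, and \emph{peripheral} otherwise. Set $\rho:=\frac1{2M}$.

\begin{lem}\label{lem:cells}
For each $k\ge1$ there is a stationary family $\Cc_k$ of disjoint balls, called cells, which is determined by the grids and the objects of the active blocks of level $k$. Each cell is attached to an active block $Q$ of level $k$ and is contained in $3Q$, and each block has at most one cell. The cells have radius $\ge r_{k-1}$ and diameter $\le C_0t_k$, with $C_0=C_0(d)$. Moreover, the following properties hold.
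\begin{enumerate}[(i)]
\item If the object of $Q$ is a central particle $I=x+rOK$, its cell is $B_{Mr}(x)$. We call this a \emph{fine} cell, with \emph{core} $I+\frac rMB$. Every other cell is called \emph{coarse} and has the form $B_{2s}(y)$, with \emph{core} $B_s(y)$. It satisfies $s\lesssim M^2r$ if the object of $Q$ is a peripheral particle of size $r$, and $s\lesssim t_k$ if the object is a bad child.
\item For a particle $I$, set $I^{(0)}:=I+\rho B$, and let $I^{(j)}$ be the union of $I^{(j-1)}$ and of the cells of $\Cc_j$ that meet it. Almost surely, for every particle $I$ there is a level $k=k(I)$, at least equal to that of $I$, such that $I^{(k-1)}$ is contained in the core of a cell of $\Cc_k$, and such that the center of $I$ lies in an active block of level $k$.
\end{enumerate}
\end{lem}

\begin{proof}
We first construct the cells and then check~(ii).

\step1 Construction.\\
Consider the active blocks of level $k$ whose object is not a central particle. To a peripheral particle, associate the ball $B_s(x)$ with $s=r+Mt_{k-1}$. Then $s\le2M^2r$ and $s\le t_k$. To a bad child, associate the concentric ball of radius $s=dt_k$. The ball contains $I+Mt_{k-1}B$, where $I$ is the peripheral particle in the first case, and any particle in the content of the bad child in the second.

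Set $C_0:=4d\,5^{2^d}$, and link two of these balls if their centers are at distance $\le C_0t_k$. Each linked group has at most $2^d$ elements. Indeed, $2^d+1$ linked centers would form a set of diameter less than $t_{k+1}$. Such a set meets at most $2^d$ blocks, while each block contains at most one center.

In each group, as long as two balls have intersecting doubles, delete the smaller one and multiply the radius of the other by $5$, breaking ties lexicographically. The enlarged ball contains the deleted one, and the procedure stops after fewer than $2^d$ steps. The doubles of the surviving balls are the coarse cells. They have diameter $\le C_0t_k$, and they are disjoint both within a group and between groups. A fine cell is at distance $\ge(M-1)t_k$ from all other blocks of level $k$, so it meets no other cell of $\Cc_k$. This proves~(i).

\step2 Proof of~(ii).\\
Let $Q$ be an occupied block that is not active. Either $Q$ is bad, or $Q$ is simple and its parent is occupied. In the latter case the parent has an object and an occupied child different from it, so it is bad. In both cases $Q$ is contained in a bad block, which is an object of an occupied block of higher level than $Q$. By Lemma~\ref{lem:blocks}(i) and the Borel--Cantelli lemma, each block has finitely many occupied ancestors. Starting from the block that owns $I$ and iterating, we thus reach an active block $Q$ of some level $k$, whose object is either $I$ or a bad child with $I$ in its content.

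By the bound on diameters, $I^{(j)}\subset I+(\rho+2C_0t_j)B$ for all $j$. If the object is not a central particle, we get $I^{(k-1)}\subset I+Mt_{k-1}B$, and this set lies in a coarse core by Step~1.

Now let the object be a central particle. It is then $I$ itself. The case $k=1$ is clear, so let $k\ge2$. Since $2C_0t_{k-2}\le\frac1{2M}r_{k-1}$, the set $I^{(k-2)}$ lies in the core $I+\frac rMB$. As $Q$ is simple, all its children are vacant. Hence all cells of $\Cc_{k-1}$ lie within distance $C_0t_{k-1}$ of the complement of $Q$, and none of them meets this core. Therefore $I^{(k-1)}=I^{(k-2)}$.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:clust}}
Let $G_n$ be the event that for every $k>n$ the $3^d$ blocks of level $k$ around the origin are vacant. By Lemma~\ref{lem:cells}(ii),
\begin{equation}\label{eq:Gn}
\text{on $G_n$, we have $k(I)\le n$ whenever $I+\rho B$ meets $B_{t_{n+2}/2}$},
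\end{equation}
and we have $1-\pr{G_n}\le3^d\sum_{k>n}p_k$.

Let $\Phi_k:\R^d\to\R^d$ be the identity outside the cells of $\Cc_k$. In a cell $V$, let it map $V$ into itself and collapse $\frac12V$, which contains the core, to a point. Set $\Phi:=\Phi_n\circ\dots\circ\Phi_1$. Since $\Phi_j$ maps $I^{(j-1)}$ into $I^{(j)}$, the map $\Phi$ is constant on $I+\rho B$ whenever $k(I)\le n$. It is therefore constant on any connected union of such open sets. As $|\Phi(y)-y|\le2C_0t_n$, such a union has diameter $\le4C_0t_n$.

Given $R$ large, choose $n$ with $4C_0t_n<R\le4C_0t_{n+1}$. Then $3R\le t_{n+2}/2$. By~\eqref{eq:Gn}, the event in the proposition cannot occur on $G_n$, and we conclude by Lemma~\ref{lem:blocks}(i).\qed

\section{The effective viscosity}\label{sec:visc}
This section contains the proof of Theorem~\ref{th:main}. We use Bogovskii's operator on a fixed annulus~$A$. It is a right inverse of the divergence on functions with vanishing mean, and it is bounded from $L^2(A)$ to $H^1_0(A)^d$ and from $H^1_0(A)$ to $H^2_0(A)^d$, see~\cite[Section~III.3]{Galdi}.

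\subsection{Single-particle fields and local surgery}

\begin{lem}\label{lem:single}
There are divergence-free fields $\psi_E^M\in C^\infty_c(B_M)^d$ and $\Sigma_E^M\in C^\infty_c(B_M;\Md^\Sym)$, depending linearly on $E\in\Md_0^\Sym$, such that $\D(\psi_E^M)=-E$ in $K+\frac1MB$ and
\begin{align}
\int|\!\D(\psi_E^M)|^2&\le E:PE+\tfrac CM|E|^2,\label{eq:primal}\\
\int\Big(\one_{\R^d\setminus K}\,|E+(\Sigma_E^M)^\circ|^2-|E|^2\Big)&\le-E:PE+\tfrac CM|E|^2.\label{eq:dual}
\end{align}
Moreover, $\|\Sigma_E^M\|_{L^2}\lesssim|E|$ and $\|\nabla^2\psi_E^M\|_{L^2}+\|\Sigma_E^M\|_{W^{1,\infty}}\le M^C|E|$.
\end{lem}

\begin{proof}
All operations below are linear in $E$, and we assume $|E|=1$.

\step1 Whole-space fields.\\
Let $\psi$ be the minimizer in~\eqref{eq:P}. Every divergence-free field in $H^1(K)^d$ has a divergence-free extension with compact support. By Korn's inequality in $K$, the constraint map $\psi\mapsto\D(\psi)|_K$ thus has closed range. Hence there are a Lagrange multiplier $g\in L^2(K;\Md_0^\Sym)$, extended by $0$, and a pressure $p\in L^2(\R^d)$ such that
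\[
\Sigma:=\D(\psi)+g-p\Id
\]
is divergence-free in $\R^d$. This is a Stokes system with source $\Div(g)$. The representation by the fundamental solution gives, after adding a constant to $\psi$,
\[
|y|^{-1}|\psi(y)|+|\nabla\psi(y)|+|\Sigma(y)|\lesssim|y|^{-d}\qquad\text{for $|y|\ge2$}.
\]
Testing $\Div(\Sigma)=0$ with $\psi$ yields $E:\int_K\Sigma=\int_{\R^d\setminus K}|\!\D(\psi)|^2$, and therefore
\begin{equation}\label{eq:J}
J(\Sigma):=\int_{\R^d\setminus K}|\Sigma^\circ|^2-2E:\int_K\Sigma-|K||E|^2=-E:PE.
\end{equation}

\step2 Truncation.\\
Let $\chi$ be a smooth cut-off for $B_{M/4}$ in $B_{M/2}$, and let $A$ be the annulus in between. Correcting $\chi\psi$ by Bogovskii's operator in $A$ gives a divergence-free field $\hat\psi$. Next, the field $\Sigma\nabla\chi$ is orthogonal to rigid motions, because $\Sigma$ is symmetric and divergence-free. By Korn's inequality there is $\zeta\in H^1(A)^d$ with
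\[
\int_A\D(\zeta):\D(w)=-\int_A(\Sigma\nabla\chi)\cdot w\qquad\text{for all $w\in H^1(A)^d$}.
\]
Then $\hat\Sigma:=\chi\Sigma-\one_A\D(\zeta)$ is symmetric and divergence-free in $\R^d$. The fields $\hat\psi,\hat\Sigma$ vanish outside $B_{M/2}$ and coincide with $\psi,\Sigma$ in $B_{M/4}$. By scaling and by the decay in Step~1,
\[
\|\nabla(\hat\psi-\psi)\|_{L^2}+\|\hat\Sigma-\Sigma\|_{L^2}\lesssim M^{-d/2}\le M^{-1}.
\]
A divergence-free field with compact support has vanishing integral. Thus the left-hand side of~\eqref{eq:dual} for $\hat\Sigma$ equals $J(\hat\Sigma)$. By~\eqref{eq:J}, both \eqref{eq:primal} and \eqref{eq:dual} hold for $\hat\psi,\hat\Sigma$.

\step3 Smoothing.\\
Since $K$ is convex and contains a ball around $0$, there is $\theta=1+\frac CM$ such that $K+\frac2MB\subset\theta K$ and $\theta^{-1}K+\frac1MB\subset K$. Let $\omega$ be a standard mollifier supported in $\frac1MB$, and set
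\[
\psi_E^M:=\omega*\big(\theta\hat\psi(\cdot/\theta)\big),\qquad\Sigma_E^M:=\omega*\big(\hat\Sigma(\theta\,\cdot)\big).
\]
The claims on $\psi_E^M$ and the norm bounds follow. Jensen's inequality gives
\[
\one_{\R^d\setminus K}\,|E+(\Sigma_E^M)^\circ|^2\le\omega*\big(\one_{\R^d\setminus\theta^{-1}K}\,|E+\hat\Sigma^\circ(\theta\,\cdot)|^2\big).
\]
Subtracting $|E|^2$ and integrating, we bound the left-hand side of~\eqref{eq:dual} by $\theta^{-d}J(\hat\Sigma)$.
\end{proof}

For a particle $I=x+rOK$, we set
\[
\psi_E^I(y):=rO\,\psi^M_{O^TEO}\big(O^T\tfrac{y-x}r\big),\qquad
\Sigma_E^I(y):=O\,\Sigma^M_{O^TEO}\big(O^T\tfrac{y-x}r\big)O^T,
\]
and $E:P_OE:=(O^TEO):P(O^TEO)$. Since $SO(d)$ acts irreducibly on $\Md_0^\Sym$, we have
\begin{equation}\label{eq:Schur}
\int P_O\,dO=\alpha|K|\Id.
\end{equation}

The next lemma allows us to insert such fields into a flow that is not affine.

\begin{lem}\label{lem:surgery}
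Let $V$ be a ball of radius $R$, let $v\in H^2(V)^d$ be divergence-free, and set $e:=\D(v)$ and $\bar e:=\fint_Ve$. There is a divergence-free $w\in H^2_0(V)^d$, depending linearly on $e$, with the following property. For any divergence-free $\Theta\in H^2_0(V)^d$, the strain $e':=\D(v-w+\Theta)$ equals $\bar e+\D(\Theta)$ in $\frac12V$, and
\begin{align}
\int_V|e'|^2&\le\int_V|e|^2+(1+\tfrac1M)\int_V|\!\D(\Theta)|^2+CMR^2\int_V|\nabla e|^2,\label{eq:surg1}\\
\int_V|\nabla e'|^2&\lesssim\int_V|\nabla e|^2+\int_V|\nabla\!\D(\Theta)|^2.\label{eq:surg2}
\end{align}
\end{lem}

\begin{proof}
By scaling, let $R=1$. Let $u$ be obtained from $v$ by subtracting an affine map, in such a way that $u$ and $\nabla u$ have vanishing averages. Then $u$ is divergence-free and $\D(u)=e-\bar e$. Since $|\nabla^2u|\lesssim|\nabla e|$ pointwise, Poincar\'e's inequality gives $\|u\|_{H^2(V)}\lesssim\|\nabla e\|_{L^2(V)}$. Let $\chi$ be a smooth cut-off for $\frac12V$ in $V$, and let $w$ be the correction of $\chi u$ by Bogovskii's operator in $V\setminus\frac12V$. Then $w=u$ in $\frac12V$ and $\|w\|_{H^2(V)}\lesssim\|\nabla e\|_{L^2(V)}$.

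We have $e'=\bar e+\D(u-w+\Theta)$, which gives the first claim and~\eqref{eq:surg2}. The last term has vanishing average in $V$, so that
\[
\int_V|e'|^2=|V||\bar e|^2+\int_V|\!\D(u-w+\Theta)|^2.
\]
Jensen's and Young's inequalities now give~\eqref{eq:surg1}.
\end{proof}

\subsection{Upper bound}\label{sec:upper}
We prove that
\begin{equation}\label{eq:upper}
E:\Bb E\,\le\,e^{(\alpha+\frac CM)\Lambda}|E|^2.
\end{equation}
By monotonicity we may take $\Ic=\Ic^+$. We split the proof into three steps.

\step1 Construction of a test velocity.\\
Fix divergence-free fields $\psi^\circ_E\in C_c^\infty(B_2)^d$, linear in $E$, with $\psi_E^\circ(y)=-Ey$ in $B$. Let $n\ge1$ and $v_n(y):=Ey$. For $k=n,\dots,1$, we obtain $v_{k-1}$ from $v_k$ by applying Lemma~\ref{lem:surgery} in each cell of $\Cc_k$, with $\Theta=\Theta_{\bar e}$ given by
\[
\Theta_{\bar e}:=\begin{cases}\psi^I_{\bar e}&\text{in the fine cell of a particle $I$},\\ s\,\psi^\circ_{\bar e}\big(\frac{\cdot-y}s\big)&\text{in a coarse cell $B_{2s}(y)$}.\end{cases}
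\]
Set $e_k:=\D(v_k)$. The field $v_k-v_n$ is stationary, divergence-free, and $\Fc_k$-measurable. It is square-integrable, together with its first two derivatives, by induction.

The surgery makes the strain vanish in the core of each cell. It does nothing in a cell where the strain already vanishes identically. Hence, if $e_j=0$ in $I^{(j)}$, then $e_{j-1}=0$ in $I^{(j-1)}$. By Lemma~\ref{lem:cells}(ii),
\begin{equation}\label{eq:rigid}
e_0=0\quad\text{in every particle $I$ with $k(I)\le n$}.
\end{equation}

\step2 Proof that $\Ec_k:=\expec{|e_k|^2}$ and $\Nc_k:=t_k^2\,\expec{|\nabla e_k|^2}$ satisfy
\begin{align}
\Ec_{k-1}&\le\Big(1+(\alpha+\tfrac CM)\nu_k+Cq_{k-1}\Big)\Ec_k+M^Cp_k\Nc_k,\label{eq:recE}\\
\Nc_{k-1}&\le\tfrac12\Nc_k+M^Cp_k\Ec_k.\label{eq:recN}
\end{align}
Let $Q$ be the block of level $k$ that contains the origin. By stationarity, $\Ec_{k-1}-\Ec_k$ is $|Q|^{-1}$ times the expected increase of energy in the cell $V$ attached to $Q$, if there is one. Set $e_Q:=\fint_{3Q}e_k$. Since $V\subset3Q$ and $|V|\ge M^{-C}|Q|$, Poincar\'e's inequality gives
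\[
\Big|\fint_Ve_k-e_Q\Big|^2\le M^Ct_k^2\fint_{3Q}|\nabla e_k|^2.
\]
We use this and Young's inequality to replace $\Theta_{\bar e}$ by $\Theta_{e_Q}$ in~\eqref{eq:surg1}. By~\eqref{eq:primal} and Lemma~\ref{lem:cells}(i), the increase of energy is then at most
\begin{equation}\label{eq:incr}
\one_{\{Q\text{ active}\}}\Big(c(o)+M^Ct_k^2\int_{3Q}|\nabla e_k|^2\Big),
\end{equation}
where $o$ is the object of $Q$ and
\[
c(o):=\begin{cases}
r^d\big(e_Q:P_Oe_Q+\frac CM|e_Q|^2\big)&\text{if $o$ is a central particle},\\
CM^{2d}r^d|e_Q|^2&\text{if $o$ is a peripheral particle},\\
Ct_k^d|e_Q|^2&\text{if $o$ is a bad child}.
\end{cases}
\]

We now condition on $\Fc_k$, which fixes $e_k$. All terms in~\eqref{eq:incr} are nonnegative. By Lemma~\ref{lem:blocks}(ii), at the cost of a factor $(1-q_k)^{-1}\le1+\frac CM$, we may compute with the original law of the content of $Q$ and sum $c(o)$ over all its objects. There are three contributions.
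\begin{enumerate}[---]
\item Particles at central positions give at most $(\alpha+\frac CM)\nu_k|Q||e_Q|^2$, by~\eqref{eq:Schur}.
\item Peripheral positions fill a fraction $\lesssim M/L$ of $Q$. Particles at such positions give at most $CM^{2d+1}L^{-1}\nu_k|Q||e_Q|^2=\frac CM\nu_k|Q||e_Q|^2$.
\item Bad children give at most $CL^dq_{k-1}t_k^d|e_Q|^2=Cq_{k-1}|Q||e_Q|^2$.
\end{enumerate}
Likewise, the conditional probability that $Q$ is active is at most $2p_k$. As $\expec{|e_Q|^2}\le\Ec_k$, this proves~\eqref{eq:recE}.

For both types of cells we have $\int_V|\nabla\!\D(\Theta_{\bar e})|^2\le M^Ct_k^{-2}\int_{3Q}|e_k|^2$. Since the cells are disjoint, \eqref{eq:surg2} and the same conditioning give
\[
\expec{|\nabla e_{k-1}|^2}\le C\,\expec{|\nabla e_k|^2}+M^Cp_kt_k^{-2}\Ec_k.
\]
Multiplying by $t_{k-1}^2=L^{-2}t_k^2$ yields~\eqref{eq:recN}.

\step3 Conclusion.\\
Set $m_k:=\max_{k\le j\le n}\Ec_j$. As $\Nc_n=0$, \eqref{eq:recN} and Lemma~\ref{lem:blocks}(i) give $\Nc_k\le\eta M^Cm_k$. Inserting this into~\eqref{eq:recE}, we find
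\[
m_{k-1}\le m_k\exp\Big((\alpha+\tfrac CM)\nu_k+Cq_{k-1}+\eta M^Cp_k\Big).
\]
By Lemma~\ref{lem:blocks}(i), this implies $\Ec_0\le e^{(\alpha+\frac CM)\Lambda}|E|^2$, uniformly in $n$.

The field $\psi^{(n)}:=v_0-v_n$ is stationary and divergence-free. Hence $\expec{\nabla\psi^{(n)}}=0$ and $\expec{|\nabla\psi^{(n)}|^2}=2\expec{|\!\D(\psi^{(n)})|^2}$. Along a subsequence, $\nabla\psi^{(n)}$ thus converges weakly in $L^2$ to a centered stationary gradient $\nabla\psi$, with $\Div(\psi)=0$ and with the same energy bound. By~\eqref{eq:Gn} and~\eqref{eq:rigid}, we have $\D(\psi^{(n)})+E=0$ in $\Ic^+\cap B$ on $G_n$. Since $\pr{G_n}\to1$, it follows that $\D(\psi)+E=0$ in $\Ic^+$. Averaging over the grids preserves the constraints and does not increase the energy. The averaged field is admissible in~\eqref{eq:cell}, and~\eqref{eq:upper} follows.\qed

\subsection{Lower bound}\label{sec:lower}
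We prove that
\begin{equation}\label{eq:lower}
E:\Bb E\,\ge\,e^{(\alpha-\frac CM)\Lambda}|E|^2.
\end{equation}
Let $\sigma$ be a stationary, square-integrable, symmetric, divergence-free field with $\expec\sigma=E$. Such a field is orthogonal to centered stationary gradients, see~\cite[Chapter~7]{JKO}. For any $\psi$ that is admissible in~\eqref{eq:cell}, we thus have
\begin{equation}\label{eq:duality}
|E|^2=\expec{\sigma:(\D(\psi)+E)}\le\expec{\one_{\R^d\setminus\Ic^-}|\sigma^\circ|^2}^\frac12\,\expec{|\!\D(\psi)+E|^2}^\frac12.
\end{equation}
The stress $\sigma$ is unconstrained in the particles, so no percolation argument is needed. The difficulty is that the energy of $\sigma$ must be reduced \emph{everywhere} in the fluid, including near the boundaries of larger particles. We split the proof into four steps.

\step1 Construction of a test stress.\\
Let $F_k$ be the complement of the union of the particles of $\Pc^-$ of level $>k$. Let $\Gamma_k$ be the union of the boundaries of all particles of level $>k$, and set
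\[
F_k':=\{x\in F_k:\dist(x,\Gamma_k)\ge3t_k\}.
\]
These sets depend only on the particles of level $>k$, and $B_{t_k}(x)\subset F_k$ for $x\in F_k'$.

Fix $n\ge1$. A particle of level $k\le n$ is called \emph{useful} if its center $x$ is in $F_k'$ and no other particle of level $k$ is centered in $B_{3t_k}(x)$. Useful particles belong to $\Pc^-$. Set $\sigma_k:=E$ for $k\ge n$. For $k=n,\dots,1$, define
\[
\sigma_{k-1}:=\sigma_k+\sum_I\Sigma^I_{\bar\tau_k(x)},\qquad\text{where}\quad\tau_k:=\sigma_k^\circ,\quad\bar\tau_k(x):=\fint_{B_{t_k}(x)}\tau_k,
\]
and the sum runs over the useful particles $I$ of level $k$, with centers $x$. The added fields are supported in the disjoint balls $B_{t_k}(x)$ and have vanishing integrals. Hence $\sigma_k$ is smooth, stationary, square-integrable, symmetric, and divergence-free, with expectation $E$. It depends only on the particles of level $>k$. We keep track of
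\begin{gather*}
\Ec_k:=\expec{\one_{F_k}|\tau_k|^2},\qquad
\Nc_k:=t_k^2\,\expec{\one_{F_k}|\nabla\tau_k|^2},\\
b_k(t):=\expec{\one_{F_k}\one_{\{\dist(0,\Gamma_k)<t\}}|\tau_k|^2}.
\end{gather*}
Since $B_{t_k}\subset F_k$ when $0\in F_k'$, Jensen's inequality, integration along segments, and stationarity give
\begin{equation}\label{eq:avg}
\expec{\one_{F_k'}|\bar\tau_k|^2}\le\Ec_k,\qquad
\expec{\one_{F_k'}|\tau_k-\bar\tau_k|^2}\le\Nc_k.
\end{equation}

\step2 Proof that for $k\le n$,
\begin{equation}\label{eq:recE2}
\Ec_{k-1}\le\Big(1-(\alpha-\tfrac CM)\nu_k\Big)\Ec_k+M^C\nu_k\big(b_k(3t_k)+\Nc_k\big).
\end{equation}
Let $I=x+rOK$ be useful. Set $V:=B_{t_k}(x)$, $\bar\tau:=\bar\tau_k(x)$, $h:=\tau_k-\bar\tau$, and $S:=(\Sigma^I_{\bar\tau})^\circ$. As $\int_Vh=0$, expanding the squares gives
\[
\int_{V\setminus I}|\tau_{k-1}|^2-\int_V|\tau_k|^2
\le\int_V\Big(\one_{V\setminus I}|\bar\tau+S|^2-|\bar\tau|^2\Big)+2\int_{V\setminus I}h:S-2\int_Ih:\bar\tau.
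\]
The last two terms are $\lesssim r^{d/2}|\bar\tau|\|h\|_{L^2(V)}$. By~\eqref{eq:dual} and by Young's and Poincar\'e's inequalities, the right-hand side is at most
\[
-r^d\,\bar\tau:P_O\bar\tau+\tfrac CMr^d|\bar\tau|^2+CMt_k^2\int_V|\nabla\tau_k|^2.
\]
Outside these balls, $\tau_k$ is unchanged and $F_{k-1}\subset F_k$. We sum over the useful particles by Mecke's formula~\cite{LP}, conditionally on the levels $>k$. The probability that $B_{3t_k}(x)$ contains no other center of level $k$ does not depend on $(x,r,O)$, and it is at least $1-\eta M^C$. Using~\eqref{eq:Schur}, we obtain
\[
\Ec_{k-1}\le\Ec_k-(\alpha-\tfrac CM)\nu_k\,\expec{\one_{F_k'}|\bar\tau_k|^2}+M^C\nu_k\Nc_k.
\]
By~\eqref{eq:avg} and Young's inequality,
\[
\expec{\one_{F_k'}|\bar\tau_k|^2}\ge(1-\tfrac1M)\big(\Ec_k-b_k(3t_k)\big)-M\Nc_k,
\]
and~\eqref{eq:recE2} follows.

\step3 Proof that for all $k\ge1$ and $0<t\le t_k$,
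\begin{equation}\label{eq:recN2}
\Nc_{k-1}\le2L^{-2}\Nc_k+M^C\nu_k\Ec_k,\qquad
b_{k-1}(t)\le b_k(t)+M^C\nu_k\tfrac t{t_k}\Ec_k.
\end{equation}
The first bound follows from the Lipschitz estimate on $\Sigma^M_E$, Mecke's formula, and~\eqref{eq:avg}.

For the second, note that the fields added at level $k$ vanish within distance $2t_k$ of $\Gamma_k$. The $t$-neighborhood of $\Gamma_k$ thus contributes at most $b_k(t)$ to $b_{k-1}(t)$. It remains to consider the $t$-neighborhood $Y$ of the boundaries of the particles of level $k$. By convexity, each of them contributes a volume $\lesssim t(r+t)^{d-1}$, so that $\pr{0\in Y}\le M^C\nu_k\frac t{t_k}$. Since $Y$ is independent of $(F_k,\tau_k)$,
\[
\expec{\one_Y\one_{F_k}|\tau_k|^2}\le M^C\nu_k\tfrac t{t_k}\Ec_k.
\]
The field added for a useful particle is bounded by $M^C|\bar\tau_k(x)|$, and its support meets $Y$ only in the $t$-neighborhood of the boundary of that same particle. By Mecke's formula and~\eqref{eq:avg}, the same bound therefore holds for $\expec{\one_Y|\tau_{k-1}-\tau_k|^2}$. This proves~\eqref{eq:recN2}.

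\step4 Conclusion.\\
We have $\Nc_j=0$ for $j\ge n$, and $b_j(t)\to0$ as $j\uparrow\infty$ since $\Lambda<\infty$. Iterating~\eqref{eq:recN2} gives
\begin{equation}\label{eq:err}
b_k(3t_k)+\Nc_k\le\eta M^C\sum_{j>k}L^{k-j}\Ec_j.
\end{equation}
Let $C_1$ exceed by $1$ the constant in the first factor of~\eqref{eq:recE2}. Define $m_k:=|E|^2$ for $k\ge n$ and $m_{k-1}:=(1-(\alpha-\frac{C_1}M)\nu_k)m_k$ for $k\le n$. Note that $m_j\le2^{j-k}m_k$ for $j\ge k$.

Assume that $\Ec_j\le m_j$ for all $j\ge k$, which is true for $k=n$. Then the right-hand side of~\eqref{eq:err} is at most $\eta M^Cm_k$, and~\eqref{eq:recE2} gives $\Ec_{k-1}\le m_{k-1}$. By induction,
\begin{equation}\label{eq:final}
\expec{\one_{\R^d\setminus\Ic^-}|\sigma_0^\circ|^2}=\Ec_0\le|E|^2\exp\Big(-(\alpha-\tfrac{C_1}M)\sum_{k\le n}\nu_k\Big).
\end{equation}
Inserting this into~\eqref{eq:duality} and letting $n\uparrow\infty$, we obtain~\eqref{eq:lower}.\qed

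\subsection{Proof of Theorem~\ref{th:main}}
The inclusion $\Ic\subset\Ic^+$ gives $1-\phi\ge e^{-\Lambda}$. For the converse, note that~\eqref{eq:dual} also holds with $\Sigma_E^M$ replaced by $0$ and $P$ replaced by $|K|\Id$. With this choice, the construction of Section~\ref{sec:lower} gives $\sigma_0=E$, and~\eqref{eq:final} holds with $\alpha$ replaced by~$1$. Hence
\[
1-\phi\le\pr{0\notin\Ic^-}\le e^{-(1-\frac CM)\Lambda}.
\]
As $\frac1M\le2\eta^{1/C_*}$, this is~\eqref{eq:phi} with $c=1/C_*$. Combined with~\eqref{eq:upper} and~\eqref{eq:lower}, it yields~\eqref{eq:main}.\qed

\section{Elasticity and conduction}
We now prove Theorem~\ref{th:other}. The estimates of Sections~\ref{sec:upper} and~\ref{sec:lower} use the equations only through Lemmas~\ref{lem:single} and~\ref{lem:surgery}. We give the corresponding versions of these lemmas and the resulting changes in the iteration.

\begin{proof}[Proof of Theorem~\ref{th:other}(i)]
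By~\eqref{eq:ODE}, the ratio $z=\kappa/G$ solves $z'=\frac{(3z+4)(4-3z)}{6(z+2)}$, so it stays between its initial value and $\frac43$. Up to scalar factors, the tensors $\Aa(s)$ therefore remain in a compact set of positive-definite tensors. In particular $|\Aa'|+|\Aa''|\lesssim|\Aa|$, and all constants below are uniform in $s$.

Define $P(\Aa)$ as in~\eqref{eq:P}, with the energy density $\D(\psi):\Aa\D(\psi)$ and without incompressibility. Eshelby's solution for a ball shows that~\eqref{eq:ODE} is the equation $\Aa'=|B|^{-1}P(\Aa)$, see~\cite{McLaughlin,Norris}. Lemmas~\ref{lem:single} and~\ref{lem:surgery} hold with strains measured by $\Aa$ and stresses by~$\Aa^{-1}$, with the same proofs and with plain cut-offs for the velocities. The stress in Step~1 of the proof of Lemma~\ref{lem:single} is now $\Sigma=\Aa\D(\psi)+g$, and~\eqref{eq:dual} becomes, for $\tau=\Aa E$,
\[
\int\Big(\one_{\R^d\setminus B}\,(\tau+\Sigma_E^M):\Aa^{-1}(\tau+\Sigma_E^M)-\tau:\Aa^{-1}\tau\Big)\le-E:P(\Aa)E+\tfrac CME:\Aa E.
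\]
Set $\Aa_k:=\Aa(\nu_1+\dots+\nu_{k\wedge n})$. At level $k\le n$ we use the single-particle fields of the tensor~$\Aa_{k-1}$. By Taylor's formula, with $P:=P(\Aa_{k-1})$,
\begin{align}
\Aa_{k-1}+\nu_k|B|^{-1}P&\le(1+C\nu_k^2)\Aa_k,\label{eq:T1}\\
\Aa_{k-1}^{-1}-\nu_k|B|^{-1}\Aa_{k-1}^{-1}P\Aa_{k-1}^{-1}&\le(1+C\nu_k^2)\Aa_k^{-1}.\label{eq:T2}
\end{align}

In Section~\ref{sec:upper}, set $\Ec_k:=\expec{e_k:\Aa_ke_k}$, and multiply $\Nc_k$ by $|\Aa_k|$. Consecutive weights differ by a factor at most $2$. The main term in Step~2 is the expectation of the quadratic form on the left of~\eqref{eq:T1}, evaluated at $e_k$. Since $\nu_k\le\frac1M$, we obtain~\eqref{eq:recE} with $\alpha$ replaced by $0$, while~\eqref{eq:recN} is unchanged. Step~3, where we now use $\expec{|\nabla\psi|^2}\le2\expec{|\!\D(\psi)|^2}$, gives $\bar\Aa\le e^{C\Lambda/M}\Aa(\Lambda)$.

In Section~\ref{sec:lower}, start from an arbitrary constant symmetric stress $\tau$, and take $\tau_k:=\sigma_k$. Set $\Ec_k:=\expec{\one_{F_k}\sigma_k:\Aa_k^{-1}\sigma_k}$, and multiply $\Nc_k$ and $b_k$ by $|\Aa_k^{-1}|$. By~\eqref{eq:T2}, we obtain~\eqref{eq:recE2} with $\alpha$ replaced by $0$. The bound~\eqref{eq:err} holds with $L$ replaced by $L/2$. Step~4 then gives $\Ec_0\le e^{C\Lambda/M}\tau:\Aa_n^{-1}\tau$. Choosing $\tau=\Aa_nE$ in the duality inequality and letting $n\uparrow\infty$, we get $\bar\Aa\ge e^{-C\Lambda/M}\Aa(\Lambda)$. By~\eqref{eq:phi} and $|\Aa'|\lesssim|\Aa|$, we may replace $\Aa(\Lambda)$ by $\Aa(s)$ in both bounds.
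\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:other}(ii)]
We replace strains by divergence-free vector fields $j$, and stresses by gradients. For $\xi\in\R^d$, define
\[
u(y):=\tfrac1{d-1}\,\xi\cdot y\,\min(1,|y|^{-d}),\qquad j:=\one_{\R^d\setminus B}\nabla u-\one_B\,\xi.
\]
Then $j$ is divergence-free and $\int|j|^2=\frac d{d-1}|B||\xi|^2$. The identity~\eqref{eq:J} holds with $E=\xi$, with $\nabla u$ in place of both $\Sigma$ and $\Sigma^\circ$, and with $P=\frac d{d-1}|B|\Id$. Truncate $u$ by a cut-off, truncate $j$ by a cut-off and Bogovskii's operator, and smooth both fields as before. This gives Lemma~\ref{lem:single} with $\alpha=\frac d{d-1}$.

In Lemma~\ref{lem:surgery}, we replace $\D(w)$ by the Bogovskii correction of $\chi(j-\bar j)$. It belongs to $H^1_0(V)^d$, satisfies the same bounds, and has vanishing integral. In coarse cells, we replace $\D(\psi^\circ_E)$ by a divergence-free field in $C^\infty_c(B_2)^d$ that equals $-\xi$ in $B$.

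Section~\ref{sec:upper} now produces a stationary divergence-free field $j$ with expectation $\xi$, which vanishes in $\Ic^+$ and satisfies $\expec{|j|^2}\le e^{(\alpha+\frac CM)\Lambda}|\xi|^2$. For any centered stationary gradient $\nabla u$,
\[
|\xi|^2=\expec{j\cdot(\nabla u+\xi)}\le\expec{|j|^2}^\frac12\,\expec{\one_{\R^d\setminus\Ic}|\nabla u+\xi|^2}^\frac12,
\]
hence $\bar A\ge e^{-(\alpha+\frac CM)\Lambda}\Id$. Section~\ref{sec:lower} produces test gradients with expectation $\xi$ that satisfy~\eqref{eq:final}, hence $\bar A\le e^{-(\alpha-\frac CM)\Lambda}\Id$. We conclude by~\eqref{eq:phi}.
\end{proof}

\end{document}
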